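\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\CP{\mathcal P}
\def\CS{\mathcal S}
\def\CB{\mathcal B}

\begin{document}
\title{On Anderson localization for random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Steinhaus, Rademacher or extended Rademacher random multiplicative function. We prove that for every $\lambda\ne0$ the Schr\"odinger operator
\[(H\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda\,\mathrm{Re}f(n)\,\psi(n)\]
on $\ell^2(\N)$ almost surely has pure point spectrum with exponentially decaying eigenfunctions. This settles the random multiplicative version of a problem that Bourgain left open for the M\"obius function.

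We also prove dynamical localization, and show that every eigenfunction decays at exactly the Lyapunov rate of the corresponding Anderson model. These results hold although the first $N$ values of the potential are determined by only $\pi(N)$ independent variables.
\end{abstract}
\maketitle

\section{Introduction}
This paper asks whether a random multiplicative function is disordered enough to trap a quantum particle. Let $G$ be the unit circle or the group $\{\pm1\}$, and let $f(p)$, for $p$ prime, be independent and uniform on $G$. The completely multiplicative extension of $f$ is called a \emph{Steinhaus} function in the first case and an \emph{extended Rademacher} function in the second. Multiplying the latter by $\mu^2$ gives the \emph{Rademacher} function of Wintner \cite{Win}. These are the usual models for Dirichlet characters, the Liouville function and the M\"obius function respectively.

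Throughout, $f$ is any of the three, $\lambda\neq0$ is a fixed real number, and
\begin{equation}\label{H}
(H\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n),\qquad V(n)=\lambda\,\mathrm{Re}f(n),
\end{equation}
for $n\ge1$, with $\psi(0)=0$. The spectrum of $H$ lies in $\Sigma=[-2-|\lambda|,2+|\lambda|]$.

Independent variables are an unreliable guide to the behaviour of $f$. Its partial sums are typically smaller than those of a random walk \cite{Har}, whereas its sums along suitable nonlinear polynomials are Gaussian \cite{KSX,Pyl}. For $H$, the difficulty is that distant parts of the potential partly repeat each other: for instance $f(2n)=f(2)f(n)$ for odd $n$. Repetitions are what allows a particle to tunnel.

\subsection{Localization results}
An operator displays \emph{Anderson localization} if it has an orthonormal basis of exponentially decaying eigenfunctions. For i.i.d.\ potentials in one dimension this was proved by Kunz and Souillard \cite{KS} when the law has a bounded density, and by Carmona, Klein and Martinelli \cite{CKM} for singular laws such as random signs (see also \cite{SVW,Buc}). Gorodetski and Kleptsyn \cite{GK} allowed independent values with different laws. Dependent examples include the strongly mixing potentials of Bourgain and Schlag \cite{BS} and the block factors of Damanik, Gorodetski and Kleptsyn \cite{DGK}. In these examples distant parts of the potential are independent or nearly so.

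Following a question of Sarnak, Bourgain \cite{Bou} studied the potential $V=\lambda\mu$. Here there is no absolutely continuous spectrum, by a theorem of Remling \cite{Rem}. Bourgain proved that for almost every $E$, the nonzero solutions of $H\psi=E\psi$ satisfy $\limsup n^{-1}\log|\psi(n)|>0$. He stated Anderson localization as an open problem. To our knowledge it has also been open for each of the three random models, and our first result resolves it for all of them.

\begin{theorem}\label{thm:AL}
Almost surely $H$ has pure point spectrum, and every eigenfunction satisfies
\[\limsup_{n\to\infty}\frac{\log|\psi(n)|}{n}\le-c\min(\lambda^2,1),\]
where $c>0$ is an absolute constant.
\end{theorem}

The boundary condition is prescribed, and is not averaged over. This matters: for any fixed potential, a dense $G_\delta$ set of boundary conditions gives no eigenvalues in the essential spectrum \cite{Gor,DMS}. We also show that wave packets do not spread.

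\begin{corollary}\label{cor:DL}
Almost surely, for every $m\ge1$ there is a finite $C=C(m,f,\lambda)$ such that
\[\sup_{t\in\R}|\langle e^{-itH}\delta_m,\delta_n\rangle|\le Cne^{-\sqrt n}\qquad(n\ge1).\]
In particular, every moment of the position of $e^{-itH}\delta_m$ is bounded in $t$.
\end{corollary}

Both statements follow from a local result which is uniform in the energy. By a \emph{solution at energy $E$} we mean a sequence with $\psi(0)=0$ and $H\psi=E\psi$, not necessarily square summable. We write $\Psi(n)$ for the column vector $(\psi(n+1),\psi(n))$.

\begin{theorem}\label{thm:local}
There are a constant $\beta\gg\min(\lambda^2,1)$, with absolute implied constant, and an almost surely finite $n_0$ with the following property. If $n\ge n_0$, $E\in\Sigma$, and $\psi$ is a real solution at energy $E$ with $|\psi|\le1$ on $[1,5n]$, then
\[|\psi(1)|\le e^{-\sqrt n}\qquad\text{or}\qquad\|\Psi(n)\|\le2e^{-\beta n/2}.\]
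\end{theorem}

\subsection{The rate of decay}
Chowla's conjecture suggests comparing $V$ with the stationary ergodic potential
\[\widetilde V(n)=\lambda\,b_n\,\mathrm{Re}\,\xi_n,\]
where the $\xi_n$ are independent and uniform on $G$. For completely multiplicative $f$ we take $b_n=1$, which gives the ordinary Anderson model. In the Rademacher case we take $b_n=\prod_p\mathbf 1(n\not\equiv r_p\bmod p^2)$, where the residues $r_p$ are uniform and independent of each other and of the $\xi_n$.

Let $k$ be the integrated density of states of $\widetilde V$, that is, the limiting distribution function of the eigenvalues on long intervals. It is continuous, and the Lyapunov exponent of $\widetilde V$ is given by the Thouless formula
\[\gamma(E)=\int\log|E-t|\,dk(t);\]
see \cite[Chapter 9]{CFKS}. The eigenvalues of $H$ are exceptional energies which depend on $f$, so local statistics alone do not determine how the eigenfunctions decay. Nevertheless the comparison is exact.

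\begin{theorem}\label{thm:rate}
Almost surely, every eigenfunction $\psi$ of $H$, with eigenvalue $E$, satisfies
\[\lim_{n\to\infty}\frac{\log\|\Psi(n)\|}{n}=-\gamma(E).\]
\end{theorem}

\subsection{Outline of the proofs}
Proofs of localization usually show that a window of the potential is unlikely to be resonant at a given energy, and then use independence to exclude resonances between two windows (see \cite{DK,BG}). We keep this scheme, but the independence has to be extracted from the primes. We condition on all the $f(p)$ outside a selected set of large primes, each of which affects a single site. Klurman, Shkredov and Xu \cite{KSX} used this form of conditioning to make sums of $f(P(n))$ at different scales independent.

Two things are needed from the selected primes. First, they must control many pairs of \emph{adjacent} sites. Each such pair contracts a unitary representation of $\mathrm{SL}_2(\R)$, whatever the rest of the potential may be. The use of such a contraction goes back to Shubin, Vakilian and Wolff \cite{SVW}. Second, different windows must rarely compete for the same primes.

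To state this precisely, fix an integer $K\ge1$ and $\delta>0$. For integers $2\le\ell\le\sqrt X$ and $u\in[X,8X]$, put
\[L=K\ell,\qquad y=\ell\sqrt{\log\ell},\qquad I_u=(u-L,u+L].\]
We cut $I_u$ into $2K$ \emph{blocks} of $\ell$ consecutive integers. Let $\CP_u$ be the set of primes $p>y$ dividing an element of $I_u$. Call $\{n,n+1\}$ a \emph{good pair} if both numbers are squarefree and both have a prime factor greater than $y$. Set
\[\sigma=\prod_p\Big(1-\frac2{p^2}\Big),\qquad\kappa=\frac{\sigma^2}{300}.\]
We say that $u$ is \emph{rich} if every block of $I_u$ contains at least $2\kappa\ell$ disjoint good pairs. We say that $u,u'$ are \emph{linked} if $|\CP_u\cap\CP_{u'}|>\delta\ell$.

\begin{proposition}\label{prop:top}
Let $X$ be large in terms of $K$ and $\delta$, and let $\ell=\lfloor\sqrt X\rfloor$. Then every $u\in[X,8X]$ is rich, and the $u'\in[X,8X]$ linked to $u$ can be covered by $O_{K,\delta}(1)$ intervals of length $L$.
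\end{proposition}

The second assertion is a paucity result: two windows share many large primes only when the ratio of their positions is close to a fraction of bounded height. It will imply that, at every energy, only boundedly many stretches of $[X,8X]$ are resonant. A generalized eigenvalue is then determined to high precision by the small primes, and the large primes prevent it from resonating far from the origin.

For Theorem \ref{thm:rate} we use shorter windows to bound clusters of eigenvalues. This controls the characteristic polynomial very near the real axis, and a Wronskian argument converts its size into the decay rate.

\subsection{Organization of the paper and future work}
Section \ref{sec:loc} proves the localization results, assuming Proposition \ref{prop:top}. Section \ref{sec:arith} proves that proposition and its analogue for shorter windows. Section \ref{sec:rate} proves Theorem \ref{thm:rate}.

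Our method uses the randomness of $f(p)$ in an essential way, and Bourgain's problem for $\mu$ itself remains open. It would also be interesting to treat the potentials $\mathrm{Re}f(P(n))$ with $\deg P\ge2$, and to find the local eigenvalue statistics of $H$.

\section{Proofs of Theorem \ref{thm:AL}, Corollary \ref{cor:DL} and Theorem \ref{thm:local}}\label{sec:loc}
In this section and in Section \ref{sec:rate}, $X$ runs over powers of $2$, and implied constants may depend on $\lambda$ unless stated otherwise. We write $P^+(n)$ for the largest prime factor of $n$, $H_I$ for the restriction of $H$ to an interval $I$, and $v\wedge w=\det(v,w)$. Let
\[A_n=\begin{pmatrix}E-V(n)&-1\\1&0\end{pmatrix},\qquad T(m,n)=A_m\cdots A_{n+1},\qquad T(n,m)=T(m,n)^{-1}\]
for $m\ge n$. Solutions satisfy $\Psi(m)=T(m,n)\Psi(n)$. Put $\Lambda=\log(2|\lambda|+4)$. For complex energies within distance $1$ of $\Sigma$ we have $\|A_n^{\pm1}\|\le e^\Lambda$, and hence
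\begin{equation}\label{lip}
\|T(m,n;E)-T(m,n;E')\|\le|m-n|\,e^{\Lambda|m-n|}\,|E-E'|.
\end{equation}

We begin with the deductions from the local result.

\begin{proof}[Proof of Theorem \ref{thm:AL} and Corollary \ref{cor:DL} assuming Theorem \ref{thm:local}]
Let $\rho$ be the spectral measure of the cyclic vector $\delta_1$, and let $\psi_E$ be the solution with $\psi_E(1)=1$. The functions $E\mapsto\psi_E(n)$ are the orthonormal polynomials of $\rho$. Thus $\sum n^{-2}\psi_E(n)^2<\infty$ for $\rho$-almost every $E$, which includes every eigenvalue. For such $E$ we have $|\psi_E(n)|\le C_En$. Theorem \ref{thm:local}, applied to $\psi_E/(5C_En)$, gives $|\psi_E(n)|\le10C_Ene^{-\beta n/2}$ for large $n$. Hence $\rho$ is carried by eigenvalues, and Theorem \ref{thm:AL} follows.

Let $(\psi_j)$ be a real orthonormal basis of eigenfunctions, and put $B_j=\max_{[1,5n]}|\psi_j|$. Then $\sum_jB_j^2\le5n$. For large $n$, Theorem \ref{thm:local} gives $|\psi_j(1)\psi_j(n)|\le e^{-\sqrt n}B_j^2$ for all $j$. Since $|\psi_j(m)|\le e^{\Lambda m}|\psi_j(1)|$,
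\[|\langle e^{-itH}\delta_m,\delta_n\rangle|\le\sum_j|\psi_j(m)\psi_j(n)|\le5ne^{\Lambda m-\sqrt n}.\qedhere\]
\end{proof}

Let $\nu$ be the law of $\lambda\,\mathrm{Re}f(2)$. In the next two lemmas the potential takes independent values with law $\nu$ at certain \emph{free} sites, and arbitrary fixed values in $[-|\lambda|,|\lambda|]$ elsewhere. A \emph{free pair} consists of two adjacent free sites. We fix the constants
\[j_0=\Big\lceil\frac2{|\lambda|}\Big\rceil,\qquad\theta=\frac1{1152j_0^2},\qquad\alpha=\kappa\theta,\qquad\beta=\frac\alpha8,\]
\[K=\Big\lceil\frac{32\Lambda}\alpha\Big\rceil,\qquad R=\Big\lceil\frac{4\Lambda K+4}\alpha\Big\rceil,\qquad\delta=\frac\kappa R.\]
Note that $\beta$ is at least an absolute constant times $\min(\lambda^2,1)$.

\begin{lemma}\label{lem:gap}
Let $T$ be the transfer matrix, at a real energy, across an interval containing at least $m$ disjoint free pairs. If $B,B'\subset\R^2$ have finite positive area, then
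\[\P(TB\subset B')\le(|B'|/|B|)^{1/2}e^{-\theta m}.\]
\end{lemma}

\begin{proof}
Let $\tau(g)\phi(x)=\phi(g^{-1}x)$, a unitary representation of $\mathrm{SL}_2(\R)$ on $L^2(\R^2)$. Put
\[U(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad Q=\E\,\tau(U(v)),\]
where $v$ has law $\nu$. Since $\nu$ is symmetric, $Q$ is a self-adjoint contraction. Let $\mathcal C=\{|x_1|<|x_2|\}$. We claim that
\begin{equation}\label{cone}
\|\phi\mathbf 1_{\mathcal C}\|\ge\|\phi\|/\sqrt2\quad\Longrightarrow\quad\|Q\phi\|\le e^{-\theta}\|\phi\|.
\end{equation}
Take $\|\phi\|=1$. For $|s|\ge2$ the sets $\mathcal C$, $U(s)\mathcal C$ and $U(-s)\mathcal C$ are disjoint, so $\phi$ has norm at most $1/\sqrt3$ on one of them. Hence
\[\|\tau(U(s))\phi-\phi\|\ge1/\sqrt2-1/\sqrt3>1/8.\]
As $U(s)^{j_0}=U(j_0s)$, the left side is at least $1/(8j_0)$ whenever $|s|\ge|\lambda|$. If $v'$ is an independent copy of $v$, then $\P(|v-v'|\ge|\lambda|)\ge2/9$. Therefore
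\[1-\|Q\phi\|^2=\tfrac12\,\E\|\tau(U(v-v'))\phi-\phi\|^2\ge\frac1{576j_0^2}=2\theta,\]
which proves \eqref{cone}.

Now let $\phi$ be any unit vector and $\phi_1=Q\phi$. Up to a null set, $J$ exchanges $\mathcal C$ with its complement. So \eqref{cone} applies to $\tau(J)\phi_1$ or to $\phi_1$. In the first case $\|Q\tau(J)\phi_1\|\le e^{-\theta}$. In the second, $\|\phi_1\|^2=\langle\phi,Q\phi_1\rangle\le e^{-\theta}\|\phi_1\|$. Thus $\|Q\tau(J)Q\|\le e^{-\theta}$.

Since $A_n=U(E-V(n))J$, a free pair satisfies
\[\E\,\tau(A_{n+1}A_n)=\tau(U(E))\,Q\tau(J)Q\,\tau(U(E)J).\]
Independence now gives $\|\E\,\tau(T)\|\le e^{-\theta m}$. Finally, $\langle\tau(T)\mathbf 1_B,\mathbf 1_{B'}\rangle=|TB\cap B'|$, and the lemma follows from Markov's inequality.
\end{proof}

With $L=K\ell$ as before, define
\[\Phi_\ell(u,E)=\min_{\xi\in\R^2,\ \|\xi\|=1}\ \max_\pm\|T(u\pm L,u;E)\xi\|.\]
This depends only on the potential in $I_u$. We call $u$ \emph{regular} at scale $\ell$ and energy $E$ if $\Phi_\ell(u,E)\ge e^{\beta L}$, and \emph{singular} otherwise. By \eqref{lip}, for $E,E'\in\Sigma$,
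\begin{equation}\label{stable}
\Phi_\ell(u,E')\ge2e^{\beta L},\quad|E-E'|\le e^{-2\Lambda L}\quad\Longrightarrow\quad u\text{ is regular at }E.
\end{equation}
At a regular $u$, every real solution has $\|\Psi(u)\|\le e^{-\beta L}\max_\pm\|\Psi(u\pm L)\|$. If all $u\in[a,b]$ are regular, iteration gives
\begin{equation}\label{iterate}
\|\Psi(n)\|\le e^{-\beta\min(n-a,\,b-n)}\max_{[a-L,\,b+L]}\|\Psi\|\qquad(a\le n\le b).
\end{equation}

\begin{lemma}\label{lem:window}
Let $\ell$ be large, and suppose that every block of $I_u$ contains at least $\kappa\ell$ disjoint free pairs. Then for every $E\in\Sigma$,
\[\P\big(\Phi_\ell(u,E)<2e^{\beta L}\big)\le e^{-\alpha\ell/2}.\]
\end{lemma}

\begin{proof}
The matrices $T_-=T(u-L,u)$, $T_0=T(u+\ell,u)$ and $T_+=T(u+L,u+\ell)$ are independent. Each of $T_\pm$ involves at least $\kappa L/2$ disjoint free pairs, and $\|T_-\|=\|T_-^{-1}\|$. Lemma \ref{lem:gap}, with discs of radii $1$ and $e^{\alpha L/4}$, gives
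\begin{equation}\label{norm}
\P(\|T_\pm\|\le e^{\alpha L/4})\le e^{-\alpha L/4}.
\end{equation}
Condition on $T_\pm$, and let $s_\pm$ be unit vectors in their most contracted directions. Put $M=e^{\Lambda\ell}$, so that $\|T_0\|\le M$. We claim that
\begin{equation}\label{angle}
\P\big(|T_0s_-\wedge s_+|\le1/(2M)\big)\ll\ell e^{-\alpha\ell}.
\end{equation}
After fixed rotations of the source and the target, $T_0=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $|a|=|T_0s_-\wedge s_+|$. If $|a|\le1/(2M)$, then $1/2\le|bc|\le3/2$, and so $1/(2M)\le|c|\le M$. If also $t\le|c|\le2t$, then $T_0$ maps
\[[-1,1]\times[-t/M,t/M]\quad\text{into}\quad[-2/M,2/M]\times[-3t,3t].\]
By Lemma \ref{lem:gap} this has probability at most $\sqrt6\,e^{-\alpha\ell}$. Summing over $O(\ell)$ dyadic values of $t$ proves \eqref{angle}.

Suppose that none of the events in \eqref{norm} and \eqref{angle} occurs, and put $w=T_0^{-1}s_+$. For a unit vector $\xi$ we have
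\[\|T_-\xi\|\ge e^{\alpha L/4}|\xi\wedge s_-|,\qquad\|T_+T_0\xi\|\ge e^{\alpha L/4}|\xi\wedge w|,\]
and
\[1/(2M)\le|s_-\wedge w|\le|\xi\wedge w|+M|\xi\wedge s_-|.\]
Hence $\Phi_\ell(u,E)\ge e^{\alpha L/4}/(4M^2)\ge\frac14e^{3\alpha L/16}\ge2e^{\beta L}$.
\end{proof}

We return to the potential \eqref{H}. Call $(u_1,\dots,u_R)\in[X,8X]^R$ \emph{separated} if all the $u_i$ are rich and no two are linked. Call it \emph{resonant} if there is an $E\in\Sigma$ at which all the $u_i$ are singular.

\begin{lemma}\label{lem:res}
Almost surely, the following hold for all large $X$.
\begin{enumerate}
\item For every $\ell$ with $\sqrt{\log X}\le\ell\le\sqrt X$, at most $X^Re^{-\ell}$ separated tuples are resonant.
\item Let $\ell=\lfloor\sqrt X\rfloor$. If $E\in\Sigma$ lies within $e^{-2\Lambda L}$ of an eigenvalue of $H_{[1,m]}$ for some $m\le y$, then every $u\in[X,8X]$ is regular at $E$.
\end{enumerate}
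\end{lemma}

\begin{proof}
For large $\ell$ we have $y>2L$, so a prime of $\CP_u$ divides exactly one element of $I_u$.

Fix a separated tuple, and choose at least $2\kappa\ell$ disjoint good pairs in each block of each window. Discard a pair in $I_{u_i}$ if one of its members is divisible by a prime of $\CP_{u_j}$ for some $j\ne i$. Each window loses at most $R\delta\ell=\kappa\ell$ pairs. Select the primes $P^+(n)$, where $n$ runs over the members of the remaining pairs, and condition on $f(p)$ for all other primes.

A selected prime divides one element of one window, and no element of the other windows. That element $n$ is squarefree, so $f(n)$ is $f(P^+(n))$ times a fixed element of $G$. Conditionally, therefore, the remaining pairs are free, all other sites of the windows are fixed, and the windows are independent. Apply Lemma \ref{lem:window} at each point of an $e^{-2\Lambda L}$-net of $\Sigma$, and use \eqref{stable}. The tuple is resonant with probability
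\[\ll e^{2\Lambda L}e^{-R\alpha\ell/2}\le e^{-2\ell}.\]
By Markov's inequality, (1) fails for given $X$ and $\ell$ with probability $O(e^{-\ell})$. This is summable over $\ell\ge\sqrt{\log X}$ and dyadic $X$, so the Borel--Cantelli lemma gives (1).

For (2), every $u$ is rich by Proposition \ref{prop:top}, and we condition in the same way for the single window $I_u$. The selected primes exceed $y$, so the conditioning fixes every $H_{[1,m]}$ with $m\le y$. These matrices have at most $y^2$ eigenvalues in total. By Lemma \ref{lem:window} and \eqref{stable}, (2) fails with probability at most $8Xy^2e^{-\alpha\ell/2}$, which is again summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} assuming Proposition \ref{prop:top}]
We work on the event of Lemma \ref{lem:res}. Let $n$ be large and suppose that $|\psi(1)|>e^{-\sqrt n}$. Choose $X$ with $2X\le n<4X$, and put $\ell=\lfloor\sqrt X\rfloor$, with the corresponding $L$ and $y$. Let $X_0$ be the power of $2$ with $y/16<X_0\le y/8$. Then $X_0\asymp\sqrt{n\log n}$.

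Consider first $[X_0,8X_0]$ at scale $\ell_0=\lfloor\sqrt{X_0}\rfloor$. Since $X_0^Re^{-\ell_0}<1$, no separated tuple is resonant. All points are rich, so a maximal set of pairwise unlinked points that are singular at $E$ has fewer than $R$ elements. Every other singular point is linked to one of these. By Proposition \ref{prop:top}, the singular points lie in $O(1)$ intervals of length $K\ell_0$. Hence $[X_0,8X_0]$ contains an interval of length $\gg X_0$ consisting of regular points.

At a central point $m\le y$ of this interval, \eqref{iterate} gives $\|\Psi(m)\|\le2e^{-c_1X_0}$ for some $c_1=c_1(\lambda)>0$. The restriction of $\psi$ to $[1,m]$ satisfies $\|(H_{[1,m]}-E)\psi\|=|\psi(m+1)|$. Since $L\le K\sqrt n$, it follows that
\[\operatorname{dist}(E,\operatorname{spec}H_{[1,m]})\le\frac{|\psi(m+1)|}{|\psi(1)|}\le2e^{\sqrt n-c_1X_0}\le e^{-2\Lambda L}.\]
By Lemma \ref{lem:res}(2),
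\begin{equation}\label{allreg}
\text{every }u\in[X,8X]\text{ is regular at scale }\lfloor\sqrt X\rfloor\text{ and energy }E.
\end{equation}
The point $n$ is at distance at least $n/2$ from both ends of $[X,8X]$, and $8X+L+1\le5n$. So \eqref{iterate} gives $\|\Psi(n)\|\le2e^{-\beta n/2}$.
\end{proof}

\begin{remark}
The proof is unchanged if a fixed bounded real sequence $W$ is added to $V$, once $\Sigma$ and $\Lambda$ are enlarged. Indeed, $\tau(U(E-W(n)))$ still commutes with $Q$. In particular, Theorem \ref{thm:AL} and Corollary \ref{cor:DL} hold for each prescribed boundary condition $\psi(0)=t\psi(1)$, $t\in\R$.
\end{remark}

\section{Large prime factors and paucity of linked windows}\label{sec:arith}
We now prove Proposition \ref{prop:top}, together with the following version for shorter windows. In this section $K$ and $\delta$ are arbitrary but fixed, and $o(1)$ refers to $\ell\to\infty$.

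\begin{proposition}\label{prop:short}
Let $\ell$ be large in terms of $K$ and $\delta$, and let $\ell\le X^{3/10}$. All but $O_{K,\delta}(X/\ell)$ integers $u\in[X,8X]$ are rich and are linked to only $O_{K,\delta}(X/\ell)$ integers $u'\in[X,8X]$.
\end{proposition}

Hildebrand \cite{Hil} showed that consecutive integers with large prime factors have positive lower density. We need them to be squarefree and to occur in short intervals, and for this we use Chebyshev's method.

Fix a block $\CB\subset[X/2,9X]$. Let $\CS$ be the set of $n\in\CB$ for which $n$ and $n+1$ are squarefree, and put
\[\CS_i=\{n\in\CS:P^+(n+i)>y\}\qquad(i=0,1).\]
Let $Z(\CB)$ be the number of $n\in\CB$ with $p^2\mid n(n+1)$ for some prime $p>\ell$.

\begin{lemma}\label{lem:cheb}
Uniformly in $\CB$, we have $(\sigma-o(1))\ell-Z(\CB)\le|\CS|\le(\sigma+o(1))\ell$, and
\begin{equation}\label{cheb}
\sum_{n\in\CS}\ \sum_{p\mid n+i,\ p\le y}\log p\le(\sigma+o(1))\,\ell\log\ell\qquad(i=0,1).
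\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $z\ge2$, and put $\sigma_z=\prod_{p\le z}(1-2/p^2)$. Let $\CS'\supset\CS$ consist of the $n\in\CB$ with $p^2\nmid n(n+1)$ for all $p\le z$. The Chinese remainder theorem gives $|\CS'|=\sigma_z\ell+O_z(1)$. Also
\[|\CS'\setminus\CS|\le2\ell/z+2\pi(\ell)+Z(\CB).\]
For $p>z$, the number of $n\in\CS'$ with $p\mid n+i$ is $\sigma_z\ell/p+O_z(1)$. By the estimates of Mertens and Chebyshev, the sum in \eqref{cheb} is at most
\[\sigma_z\ell\log y+O_z(\ell+y)=(\sigma_z+o(1))\,\ell\log\ell.\]
Letting $z\to\infty$ completes the proof.
\end{proof}

To show that $u$ is rich, it suffices to prove
\begin{equation}\label{enough}
|\CS_0\cap\CS_1|\ge\sigma^2\ell/65
\end{equation}
for each block of $I_u$. Indeed, remove the last element of the block from $\CS_0\cap\CS_1$ and keep the more frequent parity. This leaves at least $\sigma^2\ell/150=2\kappa\ell$ disjoint good pairs $\{n,n+1\}$ inside the block.

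\begin{proof}[Proof of Proposition \ref{prop:top}]
\emph{Richness.} Here $Z(\CB)\le2\pi(4\sqrt X)=o(\ell)$, so $|\CS|=(\sigma+o(1))\ell$. Since $y^2>10X$, each $n+i$ has at most one prime factor above $y$. Subtracting \eqref{cheb} from $\sum_{n\in\CS}\log(n+i)$ gives
\begin{equation}\label{mass}
\sum_{n\in\CS_i}\log P^+(n+i)\ge(\sigma/2-o(1))\,\ell\log X.
\end{equation}
We need $\CS_i$ to contain more than half of $\CS$, and we gain this because few of the prime factors are close to $X$.

Put $\eta=\sigma/32$. If $P^+(n+i)>X^{1-\eta}$, then $n+i=ap$ with $a\le10X^\eta$. An interval of length $t>1$ contains at most $2t/\log t$ primes, by the Brun--Titchmarsh inequality \cite{MV}. So the number of such $n$ is at most
\[\sum_{a\le10X^\eta}\frac{2\ell}{a\log(\ell/a)}\le8\eta\ell.\]
Now \eqref{mass} yields $(1-\eta)|\CS_i|+8\eta^2\ell\ge(\sigma/2-o(1))\ell$. As $8\eta^2=\sigma\eta/4$, we get $|\CS_i|\ge(\sigma/2+\sigma\eta/4-o(1))\ell$. Hence
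\[|\CS_0\cap\CS_1|\ge|\CS_0|+|\CS_1|-|\CS|\ge(\sigma^2/64-o(1))\ell,\]
which proves \eqref{enough}.

\emph{Paucity.} Each $p\in\CP_u\cap\CP_{u'}$ divides some $n\in I_u$ and some $n'\in I_{u'}$, and different primes give different $n$. Write $n'/n=a'/a$ in lowest terms. Then
\begin{equation}\label{frac}
a\mid n,\qquad a\le\frac{9X}y\le L,\qquad\Big|\frac{a'}a-\frac{u'}u\Big|\le\frac{18L}X.
\end{equation}
A given fraction therefore arises from at most $3L/a$ primes. Distinct fractions with $q\le a<2q$ differ by at least $(2q)^{-2}$, so $O(1+q^2L/X)$ of them satisfy \eqref{frac}. Summing over dyadic $q$, the number of primes for which $a>a_0$ is
\[\ll\sum_q\Big(\frac Lq+\frac{qL^2}X\Big)\ll\frac L{a_0}+\frac{L^2}y=\Big(\frac K{a_0}+\frac{K^2}{\sqrt{\log\ell}}\Big)\ell.\]
This is at most $\delta\ell$ if $a_0=a_0(K,\delta)$ and $X$ are large. So if $u$ and $u'$ are linked, \eqref{frac} holds for some $a\le a_0$ and $a'\le18a_0$. For each of these boundedly many fractions, $u'$ lies within $144L$ of $a'u/a$.
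\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Implied constants may depend on $K$ and $\delta$.

\emph{Richness.} Only $O(X/\ell)$ integers up to $10X$ are divisible by $p^2$ for some $p>\ell$, and each affects $O(L)$ windows. So for all but $O(X/\ell)$ values of $u$, every block of $I_u$ has $Z(\CB)\le\sigma\ell/10$. An element of $\CS\setminus\CS_i$ contributes at least $\log(X/2)$ to \eqref{cheb}, and hence $|\CS\setminus\CS_i|\le(3\sigma/10+o(1))\ell$. For these blocks $|\CS_0\cap\CS_1|\ge(3\sigma/10-o(1))\ell$, which gives \eqref{enough}.

\emph{Paucity.} For $p>y>2L$, put $g_p(u)=\mathbf 1(p\in\CP_u)-2L/p$. This function has period $p$. Over one period, $\sum g_p=0$, $\sum|g_p|\le4L$ and $\sum g_p^2\le2L$. If $p\ne p'$, the Chinese remainder theorem shows that the sum of $g_pg_{p'}$ over any interval is at most $16L^2$ in absolute value. Thus, for finitely many weights $w_p\ge0$,
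\begin{equation}\label{var}
\sum_{u\in[X,8X]}\Big(\sum_pw_pg_p(u)\Big)^2\ll XL\sum_p\frac{w_p^2}p+L^2\Big(\sum_pw_p\Big)^2.
\end{equation}

First take $w_p=1/p$ for $y<p\le9X$. The right side is $\ll XL/y^2+L^2(\log\log X)^2\ll X/\ell$, and $\sum_{p>y}2L/p^2=o(1)$. Hence, for all but $O(X/\ell)$ values of $u$,
\[\sum_{p\in\CP_u}\frac1p\le\frac\delta{4K}.\]
Fix such a $u$. If $u'$ is linked to $u$, then $\sum_{p\in\CP_u}g_p(u')\ge\delta\ell/2$. Apply \eqref{var} in the variable $u'$, with $w_p=\mathbf 1(p\in\CP_u)$. Since $|\CP_u|\ll L\log X$, the right side is $\ll XL+L^4\log^2X\ll X\ell$. So there are $O(X/\ell)$ such $u'$.
\end{proof}

\section{The rate of decay: proof of Theorem \ref{thm:rate}}\label{sec:rate}
Let $E_1,\dots,E_n$ be the eigenvalues of $H_{[1,n]}$, and put
\[k_n(t)=\frac1n\#\{j:E_j\le t\},\qquad D_n(\zeta)=\prod_{j\le n}(\zeta-E_j).\]
We repeatedly use the fact that a perturbation of rank $r$ changes an eigenvalue counting function by at most $r$. Changing one value of the potential has rank one, and cutting an interval in two has rank two. In almost sure statements, implied constants may depend on $f$.

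\subsection*{Step 1: the density of states}
We claim that almost surely
\begin{equation}\label{dos}
\sup_t|k_n(t)-k(t)|\ll1/\log n.
\end{equation}
(For the independence of a fixed number of consecutive values of $f$, compare \cite{Naj}.)

Let $n$ be large, let $d$ be a prime in $(\log n,2\log n]$, and put $z=(\log n)^{10}$. Cut $[1,n]$ into consecutive intervals $B$ of length $d$ and a shorter remainder. Let $N_B(t)$ count the eigenvalues of $H_B$ up to $t$, and let $\widetilde N(t)$ be the same count for $\widetilde V$ on $[1,d]$. With $F(t)=n^{-1}\sum_BN_B(t)$, the rank bound gives
\[k_n(t)=F(t)+O(1/d),\qquad k(t)=d^{-1}\E\widetilde N(t)+O(1/d).\]

Call $B$ \emph{clean} if each $m\in B$ has $P^+(m)>z$ and $P^+(m)^2\nmid m$. By Rankin's bound, at most $n^{9/10+o(1)}$ integers up to $n$ have $P^+(m)\le z$. So $O(n/z)$ intervals are not clean. For a clean $B$, condition on all primes other than the $P^+(m)$, $m\in B$. This shows that $V|_B$ has the law of $(\lambda b(m)\,\mathrm{Re}\,\xi_m)_{m\in B}$, where $b=\mu^2$ in the Rademacher case and $b=1$ otherwise. In the same way, two clean intervals which share no prime factor above $z$ carry independent potentials. Only $O(n^2/z)$ pairs of integers up to $n$ share such a prime. Hence
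\[\operatorname{Var}F(t)\ll d^2/z\ll(\log n)^{-8}.\]

We also have $\E F(t)=k(t)+O(1/\log n)$. This is immediate when $b=1$. In the Rademacher case, keep only the primes $p\le\frac1{10}\log n$ in the definitions of $\mu^2(m)$ and of $b_m$. This changes a proportion $O(1/\log n)$ of the sites (in expectation, for $b_m$). The truncated sequences have a common period $q\le n^{1/3}$ which is coprime to $d$. So the left endpoints of the intervals $B$ are equidistributed modulo $q$, with error $O(qd/n)$ in total variation. A uniform shift of the truncated $\mu^2$ has the law of the truncated $(b_m)$, and the formula for $\E F(t)$ follows.

Since $k$ is continuous, we may choose $O(\log n)$ points of $\Sigma$, including its endpoints, between which $k$ increases by at most $1/\log n$. Apply Chebyshev's inequality at these points and use monotonicity. For a suitable constant, \eqref{dos} fails at $n$ with probability $O((\log n)^{-5})$. This is summable along $n=\lfloor e^{\sqrt j}\rfloor$. Consecutive terms of this sequence have ratio $1+O(1/\log n)$, so the rank bound gives \eqref{dos} for all large $n$.

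From now on we fix an $f$ for which \eqref{dos} and the conclusions of Lemma \ref{lem:res} hold.

\subsection*{Step 2: clusters of eigenvalues}
Let $\mathcal N_n(E,h)=\#\{j:|E_j-E|\le e^{-h}\}$. We show that, for large $n$ and uniformly in $E\in\Sigma$,
\begin{equation}\label{cluster}
\mathcal N_n(E,h)\ll nh^{-2}+n^{2/5}\qquad\text{for }h\ge\tfrac12(\log n)^{2/3}.
\end{equation}

Let $X$ be large and $\sqrt{\log X}\le\ell\le X^{3/10}$. Only $O(X/\ell)$ points of $[X,8X]$ are singular at scale $\ell$ and energy $E$. Otherwise, by Proposition \ref{prop:short}, we could build a separated tuple of singular points greedily, with at least $X/\ell$ choices at each stage. Since $(X/\ell)^R>X^Re^{-\ell}$, this would contradict Lemma \ref{lem:res}(1). Some residue class modulo $L$ therefore contains only $s\ll X/\ell^2$ of these singular points.

Let $I=[X,X']$ with $X'<2X$. We claim that $H_I$ has $O(X/\ell^2)$ eigenvalues within $e^{-3\Lambda L}$ of $E$. As $L\ll X/\ell^2$, we may assume that $|I|>4L$. Let $u_0<\dots<u_t$ be the members of our residue class in $[X,X'-1]$.

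Suppose that there are more than $2s+4$ such eigenvalues. The real span of their eigenvectors then contains a unit vector $\phi$ for which $Y(m)=(\phi(m+1),\phi(m))$ vanishes at $u_0$, at $u_t$ and at every singular $u_i$. Put $r=(H_I-E)\phi$, so that $\|r\|_2\le e^{-3\Lambda L}$, and extend $\phi$ and $r$ by zero. For $m\in I$ we have $Y(m)=A_mY(m-1)+(r(m),0)$. Hence, for $m\in I$ with $|m-u_i|\le L$,
\[\|Y(m)-T(m,u_i)Y(u_i)\|\le\varepsilon_i:=e^{\Lambda L}\sum_{|m'-u_i|\le L}|r(m')|.\]
By Cauchy--Schwarz, $\|\varepsilon\|_2^2\ll Le^{-4\Lambda L}$.

Put $a_i=\|Y(u_i)\|$. For $0<i<t$, either $a_i=0$ or $u_i$ is regular, so
\[e^{\beta L}a_i\le a_{i-1}+a_{i+1}+\varepsilon_i.\]
Since $a_0=a_t=0$ and $e^{\beta L}\ge3$, this gives $\|a\|_2\le\|\varepsilon\|_2$. Every $m\in I$ is within $L$ of some $u_i$. Thus
\[1=\|\phi\|_2^2\ll L\sum_i(e^{\Lambda L}a_i+\varepsilon_i)^2\ll L^2e^{-2\Lambda L},\]
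which is false for large $\ell$. This proves the claim.

Now cut $[1,n]$ at the powers of $2$. On each piece with $X$ large, apply the claim with $\ell=\lfloor\min(h/(3\Lambda K),X^{3/10})\rfloor$. That piece contributes $O(Xh^{-2}+X^{2/5})$. The cuts and the remaining pieces contribute $O(\log n)$, and \eqref{cluster} follows.

\subsection*{Step 3: the size of the determinants}
Fix $E\in\Sigma$, and put
\[g(h)=\log|D_n(E+ie^{-h})|,\qquad h_0=(\log n)^{2/3},\qquad h_1=n^{11/20}.\]
The function $t\mapsto\log|E+ie^{-h_0}-t|$ has total variation $O(h_0)$ on $\Sigma$. By \eqref{dos}, integration by parts and monotone convergence,
\begin{equation}\label{g0}
\frac{g(h_0)}n=\int\log|E+ie^{-h_0}-t|\,dk(t)+o(1)=\gamma(E)+o(1).
\end{equation}
Moreover,
\[0\le-g'(h)=\sum_j\frac{e^{-2h}}{(E-E_j)^2+e^{-2h}}\le\mathcal N_n(E,h/2)+ne^{-h}.\]
By \eqref{cluster}, $g(h_0)-g(h_1)\ll n/h_0+n^{19/20}=o(n)$. Therefore
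\begin{equation}\label{det}
|D_n(E+ie^{-h_1})|=e^{(\gamma(E)+o(1))n}.
\end{equation}

From \eqref{g0} we also get $|D_n(E)|\le e^{(\gamma(E)+o(1))n}$. The same bound holds for the characteristic polynomials on $[1,n-1]$, $[2,n]$ and $[2,n-1]$, because their counting functions differ from $nk_n$ by $O(1)$. Up to sign, these four polynomials are the entries of $T(n,0)$. So every nonzero solution at energy $E$ satisfies the Craig--Simon type bound \cite{CS}
\begin{equation}\label{lower}
\|\Psi(n)\|\ge\|\Psi(0)\|/\|T(n,0)\|\ge e^{-(\gamma(E)+o(1))n}.
\end{equation}

\subsection*{Step 4: from determinants to eigenfunctions}
Let $\psi$ be an eigenfunction with eigenvalue $E$ and $\psi(1)=1$. The proof of Theorem \ref{thm:local}, applied to $\psi/\|\psi\|_\infty$, shows that \eqref{allreg} holds for all large $X$. We deduce that there is an $m_0$ such that
\begin{equation}\label{back}
\text{for each }m\ge m_0,\text{ some }m'\in[m-2K\sqrt m,\,m)\text{ has }\|\Psi(m')\|\ge4\|\Psi(m)\|.
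\end{equation}
Indeed, let $u$ maximize $\|\Psi\|$ on $[m,\infty)$. It is regular at a scale with $L\le K\sqrt u$ and $e^{\beta L}\ge4$. By maximality the growth must occur to the left. So $m'=u-L$ satisfies $\|\Psi(m')\|\ge4\|\Psi(u)\|$, and hence $m'<m$. This forces $u\le4m$, and thus $m'\ge m-2K\sqrt m$.

Let $n$ be large and $\eta=e^{-n^{11/20}}$. Let $\chi$ be the solution at energy $E+i\eta$ with $\chi(1)=1$, and put $\Xi(m)=(\chi(m+1),\chi(m))$. Then $\chi(n+1)=D_n(E+i\eta)$. The two recurrences give the Wronskian identity
\[|\Psi(m)\wedge\Xi(m)|=\eta\,\Big|\sum_{j\le m}\psi(j)\chi(j)\Big|.\]
Choose $m\in[0,n]$ to maximize $\|\Psi(m)\|\,\|\Xi(m)\|$. For this $m$ the right side is at most $n\eta\|\Psi(m)\|\,\|\Xi(m)\|$. Orthogonal projection onto the real vector $\Psi(m)$ therefore gives
\[\Xi(m)=c\,\Psi(m)+w,\qquad\|w\|\le n\eta\|\Xi(m)\|,\qquad|c|\,\|\Psi(m)\|\ge\tfrac12\|\Xi(m)\|.\]

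Suppose that $m\ge m_0$, and take $m'$ from \eqref{back}. By \eqref{lip},
\[\|\Xi(m')-c\,\Psi(m')\|\le2n\eta\,e^{2\Lambda K\sqrt n}\|\Xi(m)\|\le\|\Xi(m)\|.\]
Since $|c|\,\|\Psi(m')\|\ge2\|\Xi(m)\|$, we obtain $\|\Xi(m')\|\ge\|\Xi(m)\|$. Together with \eqref{back}, this contradicts the choice of $m$.

Hence $m<m_0$, and $\|\Psi(n)\|\,\|\Xi(n)\|\le e^{2\Lambda m_0}$. By \eqref{det},
\[\|\Psi(n)\|\le\frac{e^{2\Lambda m_0}}{|D_n(E+i\eta)|}=e^{-(\gamma(E)+o(1))n}.\]
Combined with \eqref{lower}, this proves Theorem \ref{thm:rate}.\qed

\end{document}
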